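\documentclass[11pt,a4paper]{scrartcl}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.65cm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sX}{\mathsf X}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sW}{\mathsf W}
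\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\newcommand{\provedin}[1]{\par\noindent\emph{Proof:} \S\ref{#1}.\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\title{Failure of the area law for mixed states\\
with exponentially decaying correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finite correlation length is commonly taken to mean that a region of a many-body system shares information with its complement only through its boundary.
Brand\~ao and Horodecki proved this for pure states in one dimension and asked whether it also holds for mixed states, in terms of the mutual information.
We show that it does not, and we determine the order of the largest possible violation.

Specifically, for every sufficiently large fixed \(\xi\) we construct mixed states of qubit chains in which the covariance of any two norm-one observables at distance \(l\ge\xi\) is at most \(2^{-l/\xi}\).
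The supports of the observables are arbitrary, and there is no prefactor depending on their sizes.
Nevertheless, an interval of \(L\) qubits shares at least \(\frac1{32}L^{1-C/\xi}\) exactly distillable Bell pairs with its complement.
Conversely, for every state with this decay, the mutual information of an interval and its complement is \(O(L^{1-c/\xi})\).
Here \(c,C>0\) are absolute constants, so the optimal growth exponent is \(1-\Theta(1/\xi)\).

The violation for the mutual information persists for classical probability distributions and for translation-invariant states on rings.
Our states on chains have no efficient approximation by matrix product operators.
In two and more dimensions, exponential decay of correlations is compatible with a volume law for the distillable entanglement of mixed states.
\end{abstract}

\tableofcontents

\section{Introduction}

Decay of correlations and area laws are two ways of expressing that a state of an extended quantum system has only short-range structure.
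The first compares expectation values of distant observables.
The second bounds the total information shared by a region and its complement, and it underlies the description of many-body states by tensor networks.
Decay of correlations is often the easier property to establish; for unique gapped ground states it holds in every dimension \cite{HK06,NS06}.
It is therefore natural to ask when it implies an area law.

We consider a state \(\rho\) of a finite chain of qubits.
For disjoint sets of sites \(X,Y\), put
\begin{equation}
 \Cor(X:Y):=\sup_{\|f\|,\|g\|\le1}
 \bigl|\tr\bigl((f\otimes g)(\rho_{XY}-\rho_X\otimes\rho_Y)\bigr)\bigr|,
 \label{eq:cor}
\end{equation}
where \(f\) acts on \(X\) and \(g\) acts on \(Y\).
The state has correlation length at most \(\xi\) if \(\Cor(X:Y)\le2^{-\dist(X,Y)/\xi}\) for all \(X,Y\) beyond some fixed distance.
For a single pair of regions, a small value of \eqref{eq:cor} says little about entropy.
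Data-hiding states \cite{DLT02}, random states \cite{HLW06}, and states built from expanders \cite{Hastings07b} combine tiny covariances with a large mutual information.
Brand\~ao--Horodecki \cite{BH13,BH15} showed that such behavior cannot occur for all pairs of regions at once if \(\rho\) is pure.
A finite correlation length then bounds the entropy of every interval by a constant.
This recovers the area law of Hastings \cite{Hastings07} and gives matrix product approximations of polynomial bond dimension.
Cho \cite{Cho18} later found a simpler proof with better constants.

For mixed states, the entropy of an interval \(A\) can be extensive without any correlations, and the appropriate quantity is the mutual information \(I(A:A^c)\).
The mixed-state bound of \cite{BH15} carries a factor equal to the max-entropy of the whole state, so it is empty when that entropy is extensive.
In the list of open problems at the end of \cite{BH15}, the authors ask whether exponential decay of correlations implies an area law for \(I(A:A^c)\) for general mixed states.

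We answer this question in the negative.
Let \(I_\xi(L)\) be the supremum of \(I(A:A^c)\) over intervals \(A\) of length \(L\), in all chains and states with \(\Cor(X:Y)\le2^{-\dist(X,Y)/\xi}\) at all distances \(\dist(X,Y)\ge\xi\).
Theorems~\ref{thm:violation} and~\ref{thm:subvolume} give, for \(\xi\ge2^{11}\) and \(L\ge\xi\),
\begin{equation}
 \tfrac1{16}\,L^{1-1024/\xi}
 \;\le\;I_\xi(L)\;\le\;
 32\,L^{1-1/(512\xi)}+768\,\xi^2\sqrt L.
 \label{eq:two-sided}
\end{equation}
Thus a fixed correlation length allows every growth exponent below one, provided that it is large enough, but it never allows a volume law.
The distance of the optimal exponent from one is of exact order \(1/\xi\).
In our examples, half of the mutual information is distillable entanglement, which is the largest possible fraction.
We have not tried to optimize the numerical constants.

Earlier area laws for mixed states use more than decay of covariances.
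Wolf--Verstraete--Hastings--Cirac \cite{WVHC08} prove one for Gibbs states of local Hamiltonians, and another for states with a finite correlation length defined through the mutual information itself.
Bluhm--Capel--P\'erez-Hern\'andez \cite{BCP22} show that the mutual information decays exponentially in Gibbs states of translation-invariant chains.
Kastoryano--Eisert \cite{KE13} and Brand\~ao--Cubitt--Lucia--Michalakis--P\'erez-Garc\'ia \cite{BCLMP15} obtain area laws up to logarithmic corrections for classes of stationary states of rapidly mixing dissipative dynamics.
To our knowledge, for general mixed states with exponentially decaying covariances, neither an example with unbounded mutual information nor a sublinear upper bound was previously available.

Our construction starts from a linear code whose coordinates are the edges of a graph of bounded degree.
Each codeword defines a stabilizer, which acts on every edge by a Pauli operator at both ends, multiplied by a phase that is bilinear in classical registers at the two ends.
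If an edge is cut by a bipartition, no product observable can reproduce this phase.
The relevant estimate is Lindsey's lemma, which also underlies the inner-product extractor of Chor--Goldreich \cite{CG88}.
It gives one small factor for each cut edge in the support of the codeword.
The entanglement is unaffected, since the phases can be removed once the classical registers are announced.

The difficulty is to obtain enough of these factors for every codeword and every pair of regions, with registers of fixed size.
For regions at distance \(l\), we divide the chain into dyadic cells of length comparable to \(l\) and enlarge the regions to a bipartition of the cells.
Two properties are then needed.
First, a codeword that is nonzero on a cell must be nonzero on a fixed fraction of it.
We enforce this by one step of Varshamov's random-code argument \cite{Varshamov57} at each scale, while controlling a weight enumerator so that the relative distance does not deteriorate.
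Each scale costs a fraction of order \(1/\xi\) of the dimension, which explains the exponent in \eqref{eq:two-sided}.
Second, the support of every codeword must be connected in the graph, since otherwise its components could be measured separately.
We enforce this with polylogarithmically many copies of the code and shifts from a small-bias set \cite{NN93,AR94}.

For the upper bound, we compare the mutual information of windows of different lengths.
The comparison across scales follows the idea of the entropy arguments in \cite{Hastings07,BH15}.
Those arguments use purity to turn a small mutual information into a small entropy.
We use instead that a short window is almost independent of everything far from it, so all the information it shares must be lost at intermediate scales.

Section~\ref{sec:results} contains the definitions and the statements.
In Section~\ref{sec:states} we associate a state with a code on a graph and estimate its correlations and its entanglement.
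Section~\ref{sec:construction} supplies the codes and graphs, and Section~\ref{sec:subvolume} proves the upper bound.
Section~\ref{sec:extensions} treats matrix product operators, translation invariance, and higher dimensions.

\section{Setting and main results}
\label{sec:results}

\subsection{Setting and assumptions}

A chain consists of qubits at the sites \(1,\ldots,N\), and \(\dist(X,Y):=\min_{x\in X,y\in Y}|x-y|\).
Logarithms have base two.
We write \(S\) for the von Neumann entropy and
\[
 I(X:Y):=S(X)+S(Y)-S(XY),\qquad
 I(X:Y\,|\,B):=I(X:YB)-I(X:B).
\]
We use \(I(X:Y)\le2|X|\) and strong subadditivity, \(I(X:Y\,|\,B)\ge0\) \cite{LR73}.

\begin{definition}[Exponential decay of correlations]
\label{def:decay}
Let \(\xi,l_0\ge1\).
A state has \emph{\((\xi,l_0)\)-exponential decay of correlations} if
\[
 \Cor(X:Y)\le2^{-\dist(X,Y)/\xi}
\]
for all nonempty sets of sites \(X,Y\) with \(\dist(X,Y)\ge l_0\).
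\end{definition}

This is the definition of \cite{BH15}, up to the convention for counting the separation.
The sets \(X\) and \(Y\) need not be intervals and may be interlaced.

\begin{definition}[Exact distillation]
\label{def:bell}
A state \emph{contains \(\nu\) Bell pairs across \(A\)} if the following protocol produces exactly \(\nu\) Bell pairs between \(A\) and \(A^c\) with probability one.
Both sides measure some of their qubits in the computational basis, the outcomes in \(A\) are sent to \(A^c\), and each side applies a unitary depending on the outcomes available to it and discards some qubits.
\end{definition}

In particular, the one-way distillable entanglement of such a state is at least \(\nu\).

\subsection{Violation of the area law and its optimal order}

\begin{theorem}[Power-law entanglement at finite correlation length]
\label{thm:violation}
Let \(\xi\ge2^{11}\), and let \(L\ge\xi\) be an integer.
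There are an integer
\[
 \nu\ge\tfrac1{32}\,L^{1-1024/\xi}
\]
and a state \(\rho\) on a chain of \(N\le\xi^2L(\log L)^2\) qubits with the following properties, where \(A:=\{1,\ldots,L\}\).
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item \emph{Correlations.}
The state \(\rho\) has \((\xi,\xi)\)-exponential decay of correlations.
\item \emph{Entanglement.}
The state \(\rho\) contains \(\nu\) Bell pairs across \(A\), and \(I(A:A^c)=2\nu\).
\item \emph{Classical version.}
The probability distribution obtained by measuring every qubit in the computational basis has \((\xi,\xi)\)-exponential decay of correlations and satisfies \(I(A:A^c)=\nu\).
\end{enumerate}
\end{theorem}
\provedin{subsec:violation-proof}

The next theorem shows that the exponent cannot be improved beyond the value of the numerical constant.

\begin{theorem}[Subvolume law]
\label{thm:subvolume}
Suppose that a state of a qubit chain has \((\xi,l_0)\)-exponential decay of correlations.
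Then every interval \(A\) of length \(L\) satisfies
\[
 I(A:A^c)\le32\,L^{1-1/(512\xi)}+768\,\xi\,l_0\sqrt L.
\]
\end{theorem}
\provedin{sec:subvolume}

\begin{remark}
\label{rem:scope}
The proof of Theorem~\ref{thm:subvolume} uses the decay only when \(X\) is an interval and \(Y\) is the complement of a larger interval.
Hence \eqref{eq:two-sided} holds for every version of Definition~\ref{def:decay} between this one and the version for arbitrary sets.
Both theorems also hold on a ring, with the same proofs.
Since a site of dimension \(d\) can be embedded in \(\lceil\log d\rceil\) qubits, Theorem~\ref{thm:subvolume} gives the exponent \(1-c/(\xi\log d)\) for general finite-dimensional spins.
\end{remark}

\subsection{Consequences and extensions}

For pure states, a finite correlation length implies an efficient matrix product description \cite{BH15}.
For mixed states this fails, even if the approximating operator is not required to be positive.

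\begin{corollary}[Matrix product operators]
\label{cor:mpo}
Let \(\rho,A,\nu\) be as in Theorem~\ref{thm:violation}.
Every operator \(\sigma\) with \(\|\rho-\sigma\|_1\le\frac12\) has operator Schmidt rank at least \(\frac34\,4^{\nu}\) across \(A\).
Consequently, for every \(\varepsilon>0\) there is a fixed correlation length at which approximation by matrix product operators can require bond dimension \(2^{N^{1-\varepsilon}}\), for arbitrarily large \(N\).
\end{corollary}
\provedin{subsec:mpo}

The violation of the area law for the mutual information does not depend on spatial inhomogeneity.

\begin{proposition}[Translation-invariant states]
\label{prop:ring}
Let \(\xi\ge2^{11}\).
For infinitely many even \(N\), there is a translation-invariant state on a ring of \(N\) qubits with \((\xi,\xi)\)-exponential decay of correlations such that every arc \(A\) of length \(N/2\) satisfies
\[
 I(A:A^c)\ge N^{1-1024/\xi}.
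\]
\end{proposition}
\provedin{subsec:ring}

The subvolume law, on the other hand, is special to one dimension.
On \(\Z^D\) we use the maximum metric.

\begin{proposition}[Volume law in higher dimensions]
\label{prop:volume}
Let \(D\ge2\), and let \(A\subseteq\Z^D\) be a cube of side \(2^{h_0}\), \(h_0\ge1\).
On a finite box containing \(A\), with \(30\) qubits per site, there is a state with \((64,1)\)-exponential decay of correlations that contains \(|A|\) Bell pairs across \(A\).
\end{proposition}
\provedin{subsec:volume}

\section{States associated with codes on graphs}
\label{sec:states}

In this section the geometry of the chain plays no role.
We reduce the correlations and the entanglement across a bipartition to two properties of a linear code.

\subsection{Definition of the states}

Let \(q=2^m\) with \(m\ge2\), and identify the space \(\C^q\), with basis \((|z\rangle)_{z\in\F_q}\), with \(m\) qubits.
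Let \(\chi(z):=(-1)^{\operatorname{Tr}z}\), where \(\operatorname{Tr}:\F_q\to\F_2\) is the field trace.
For \(\lambda,\mu\in\F_q\), define
\[
 \sX(\lambda)|z\rangle:=|z+\lambda\rangle,\qquad
 \sZ(\mu)|z\rangle:=\chi(\mu z)|z\rangle,\qquad
 \sW(\lambda,\mu):=\sX(\lambda)\sZ(\mu).
\]
Then \(\sX(\lambda)\sZ(\mu)=\chi(\lambda\mu)\sZ(\mu)\sX(\lambda)\).
The unitaries \(\sW(s)\), \(s\in\F_q^2\), are orthonormal for the normalized trace and satisfy \(\sW(s)\sW(s')=\pm\sW(s+s')\).
We denote the normalized trace on any matrix algebra by \(\tau\), and the number of nonzero entries of a vector by \(\wt\).

Let \((\cV,\cE)\) be a finite graph without loops, possibly with parallel edges, and let \(\cC\subseteq\F_q^\cE\) be a linear subspace.
Fix \(\gamma\in(\F_q\setminus\{0\})^\cE\), and put
\[
 \cC':=\{(\gamma_e\lambda_e)_{e\in\cE}\,|\,\lambda\in\cC\},\qquad
 \cS:=\cC\times\cC'.
\]
For each edge \(e\) and each endpoint \(v\) of \(e\), the vertex \(v\) carries three copies of \(\C^q\).
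One is a \emph{data register}.
The other two are \emph{key registers}, whose values in the computational basis we denote by \(x_{e,v}\) and \(y_{e,v}\).
On the total Hilbert space \(\cH\), define, for \(s=(\lambda,\mu)\in\cS\),
\begin{equation}
 T(s):=\bigotimes_{e=uv\in\cE}
 \chi\bigl(\lambda_ex_{e,u}x_{e,v}+\mu_ey_{e,u}y_{e,v}\bigr)\,
 \sW(\lambda_e,\mu_e)\otimes\sW(\lambda_e,\mu_e).
 \label{eq:stabilizer}
\end{equation}
The phase is a diagonal operator on the keys of \(e\), and the two operators \(\sW\) act on the two data registers of \(e\).
The signs in the multiplication law occur twice on every edge, so \(T(s)T(s')=T(s+s')\).
Moreover, \(\tau(T(s))=0\) for \(s\ne0\).
It follows that
\begin{equation}
 \rho_\cC:=\frac1{\dim\cH}\sum_{s\in\cS}T(s)
 \label{eq:state}
\end{equation}
is the maximally mixed state on the common fixed space of the operators \(T(s)\).
Its entropy is
\begin{equation}
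 S(\rho_\cC)=\log\dim\cH-2m\dim\cC.
 \label{eq:entropy}
\end{equation}
For \(U\subseteq\cV\), let \(\partial U\) be the set of edges with exactly one endpoint in \(U\).

\subsection{Correlations across a bipartition}

We call \(\cC\) \emph{connected} if, for every nonzero \(\lambda\in\cC\), the edges with \(\lambda_e\ne0\) form a connected graph.
The bound in the next lemma does not depend on the number of codewords.
This is what later removes all prefactors from the decay estimate.

\begin{lemma}
\label{lem:correlations}
Let \(\cC\) be connected, let \(U\subseteq\cV\), and let \(w>0\).
Suppose that every \(\lambda\in\cC\) either vanishes on \(\partial U\) or has at least \(w\) nonzero entries there.
Then, for every \(\gamma\), the state \(\rho_\cC\) satisfies
\[
 \Cor(U:U^c)\le q^{-w/2}.
\]
\end{lemma}

\begin{proof}
The codes \(\cC\) and \(\cC'\) have the same supports, so both satisfy the hypotheses.

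\step{Grouping the stabilizers by their values on the cut.}
Let \(\cS_U\) consist of the elements of \(\cS\) supported on edges with both endpoints in \(U\), and define \(\cS_{U^c}\) in the same way.
By connectedness, a codeword that vanishes on \(\partial U\) is supported on one side.
The kernel of the restriction \(s\mapsto s|_{\partial U}\) is therefore \(\cS_U\oplus\cS_{U^c}\).
Put
\[
 P:=\sum_{s\in\cS_U}T(s),\qquad P':=\sum_{s\in\cS_{U^c}}T(s).
\]
These operators are positive, satisfy \(\tau(P)=\tau(P')=1\), and act only on registers of edges inside \(U\) and \(U^c\), respectively.

Let \(\kappa,\kappa'\in\F_q^{2|\partial U|}\) denote the keys of the cut edges at their endpoints in \(U\) and in \(U^c\).
For each \(\alpha\in\cS|_{\partial U}\subseteq\F_q^{2|\partial U|}\), choose \(s_\alpha\in\cS\) with restriction \(\alpha\), and take \(s_0=0\).
By \eqref{eq:stabilizer},
\[
 T(s_\alpha)=K_\alpha(\kappa,\kappa')\,V_\alpha\otimes V'_\alpha,
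 \qquad
 K_\alpha(\kappa,\kappa'):=\prod_{i=1}^{2|\partial U|}\chi(\alpha_i\kappa_i\kappa'_i).
\]
Here \(V_\alpha\) is the product of the factors in \eqref{eq:stabilizer} for the edges inside \(U\) and of the operators \(\sW(\alpha_e)\), \(e\in\partial U\), on the data registers in \(U\).
The unitary \(V'_\alpha\) is defined analogously.

Let \(f\) and \(g\) act on \(U\) and \(U^c\), with norms at most one.
Write \(f_\kappa:=\langle\kappa|f|\kappa\rangle\) and \(g_{\kappa'}:=\langle\kappa'|g|\kappa'\rangle\) for their diagonal blocks, and define
\[
 F_\alpha(\kappa):=\tau(f_\kappa PV_\alpha),\qquad
 G_\alpha(\kappa'):=\tau(g_{\kappa'}P'V'_\alpha).
\]
Summing \eqref{eq:state} over the cosets of \(\cS_U\oplus\cS_{U^c}\) gives
\begin{equation}
 \tr\bigl((f\otimes g)\rho_\cC\bigr)
 =\sum_\alpha\EE_{\kappa,\kappa'}
   \bigl[F_\alpha(\kappa)K_\alpha(\kappa,\kappa')G_\alpha(\kappa')\bigr],
 \label{eq:cut-expansion}
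\end{equation}
where \(\kappa,\kappa'\) are independent and uniform.

\step{Orthogonality.}
The operator \(P\) acts trivially on the data registers of the cut edges.
Taking the trace over these registers shows that \(\tau(V_\alpha^*PV_\beta)=0\) for \(\alpha\ne\beta\).
For \(\alpha=\beta\), this trace equals \(\tau(P)=1\).
Hence the operators \(P^{1/2}V_\alpha\) are orthonormal, and Bessel's inequality yields
\begin{equation}
 \sum_\alpha|F_\alpha(\kappa)|^2\le\tau(f_\kappa Pf_\kappa^*)\le1,
 \qquad\text{and likewise}\qquad
 \sum_\alpha|G_\alpha(\kappa')|^2\le1.
 \label{eq:bessel}
\end{equation}
For \(g=\1\), the same orthogonality gives \(G_0=1\) and \(G_\alpha=0\) for \(\alpha\ne0\).
The expectation of \(f\) in \(\rho_\cC\) is thus \(\EE F_0\), and similarly that of \(g\) is \(\EE G_0\).
Since \(K_0=1\), the covariance of \(f\) and \(g\) is the sum of the terms with \(\alpha\ne0\) in \eqref{eq:cut-expansion}.

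\step{One factor for each cut entry.}
For \(c\ne0\), the matrix \(q^{-1/2}(\chi(cxx'))_{x,x'\in\F_q}\) is unitary.
The kernel \(\chi(cxx')\) therefore has operator norm \(q^{-1/2}\) on \(L^2\) of the uniform probability measure.
For \(c=0\), its norm is one.
As a tensor product of such kernels, \(K_\alpha\) has norm \(q^{-\wt(\alpha)/2}\), which is at most \(q^{-w/2}\) for \(\alpha\ne0\).
By the Cauchy--Schwarz inequality and \eqref{eq:bessel}, the absolute value of the covariance is at most
\[
 q^{-w/2}\sum_{\alpha\ne0}\|F_\alpha\|_{L^2}\|G_\alpha\|_{L^2}\le q^{-w/2}.
 \qedhere
\]
\end{proof}

\subsection{Entanglement across a bipartition}

The next lemma adapts the usual extraction of Bell pairs from a stabilizer state; see Audenaert--Plenio \cite{AP05}.

\begin{lemma}
\label{lem:entanglement}
Suppose that the restriction to \(\partial U\) is injective on \(\cC\), and put \(\nu:=m\dim\cC\).
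Then \(I(U:U^c)=2\nu\) in \(\rho_\cC\), and \(I(U:U^c)=\nu\) after all qubits are measured in the computational basis.
For a suitable \(\gamma\), the state \(\rho_\cC\) contains \(\nu\) Bell pairs across \(U\).
\end{lemma}

\begin{proof}
\step{Mutual information.}
Every \(T(s)\) with \(s\ne0\) has a traceless factor on a data register on each side.
Both marginals of \(\rho_\cC\) are therefore maximally mixed, and \eqref{eq:entropy} gives \(I(U:U^c)=2\nu\).
The measurement removes exactly the terms with \(\lambda\ne0\) from \eqref{eq:state}.
The resulting state has the same marginals and entropy \(\log\dim\cH-\nu\).

\step{Choice of \(\gamma\).}
Let the rows of the matrix \(\Gamma\) be the restrictions to \(\partial U\) of a basis of \(\cC\).
They are linearly independent.
By the Cauchy--Binet formula,
\[
 \det\bigl(\Gamma\operatorname{diag}(\gamma|_{\partial U})\Gamma^{\mathsf T}\bigr)
 =\sum_{\substack{J\subseteq\partial U\\|J|=\dim\cC}}(\det\Gamma_J)^2\prod_{e\in J}\gamma_e,
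\]
where \(\Gamma_J\) consists of the columns in \(J\).
This is a nonzero polynomial of degree at most one in each variable.
Since \(\F_q\setminus\{0\}\) has at least two elements, we can choose \(\gamma\) so that it does not vanish.
The pairing \(\langle\lambda,\mu\rangle:=\sum_{e\in\partial U}\lambda_e\mu_e\) of \(\cC\) and \(\cC'\) is then nondegenerate, and so is its field trace over \(\F_2\).
Choose \(\F_2\)-bases \(\lambda^1,\ldots,\lambda^\nu\) of \(\cC\) and \(\mu^1,\ldots,\mu^\nu\) of \(\cC'\) with \(\operatorname{Tr}\langle\lambda^i,\mu^j\rangle=\delta_{ij}\).

\step{Distillation.}
Let \(\sX_i\) be the product of the operators \(\sX(\lambda^i_e)\) over all data registers in \(U\), and let \(\sZ_i\) be the corresponding product of the \(\sZ(\mu^i_e)\).
Define \(\sX'_i,\sZ'_i\) on \(U^c\) in the same way.
An edge inside \(U\) contributes its commutation sign twice, so
\[
 \sX_i\sZ_j=\chi(\langle\lambda^i,\mu^j\rangle)\sZ_j\sX_i=(-1)^{\delta_{ij}}\sZ_j\sX_i.
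\]
The \(\sX_i\) are commuting self-adjoint unitaries, as are the \(\sZ_i\).
After a unitary on the data registers of \(U\), they are thus the Pauli operators of \(\nu\) qubits.
The same holds in \(U^c\).

Now both sides measure all their keys.
This measurement commutes with every \(T(s)\) and turns the phases in \eqref{eq:stabilizer} into signs.
In the conditional state, each \(\sX_i\otimes\sX'_i\) and each \(\sZ_i\otimes\sZ'_i\) has a definite value, determined by the keys.
Once the keys of \(U\) are sent to \(U^c\), Pauli corrections there make all these values equal to one.
The result is \(\nu\) Bell pairs.
\end{proof}

\section{Codes and graphs adapted to dyadic cells}
\label{sec:construction}

A \emph{cell of level \(j\)} in \(\{0,\ldots,2^K-1\}\) is a nonempty intersection of this set with an interval \([a2^j,(a+1)2^j)\), \(a\in\Z\).
We say that a linear code \(C\subseteq\F_q^{2^K}\) has \emph{cell distances} \(d_0,\ldots,d_K>0\) if the restriction of every codeword to every cell of level \(j\) is either zero or has weight at least \(d_j\).

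We will use the following fact several times.
A uniformly random subspace of codimension \(r\) in a vector space over \(\F_q\) contains a given nonzero vector with probability at most \(q^{-r}\).

\subsection{Codes with constant relative distance on every cell}

\begin{lemma}
\label{lem:code}
Let \(m\ge32\) be a power of two, and put \(q:=2^m\) and \(\delta:=1/m\).
For every \(n=2^K\), there is a linear code \(C\subseteq\F_q^n\) with cell distances \(d_j=\delta2^j\) and dimension
\[
 k\ge n^{1-8\delta}.
\]
If \(n\ge m\), it also satisfies
\begin{equation}
 \sum_{\varphi\in C}q^{-k\wt(\varphi)/n}\le q^{2\delta k}.
 \label{eq:enumerator}
\end{equation}
\end{lemma}

\begin{proof}
We construct codes \(C_j\subseteq\F_q^{2^j}\) of dimension \(k_j\) and minimum weight at least \(\delta2^j\), with \(C_{j+1}\subseteq C_j\oplus C_j\).
The restriction of a word of \(C:=C_K\) to a cell of level \(j\) then lies in \(C_j\), which gives the cell distances.

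Write \(\omega(\varphi)\) for the weight of a word divided by its length.
For a linear code \(B\), define
\[
 \cZ(B):=\sum_{\varphi\in B}q^{-\omega(\varphi)\dim B}.
\]
With this normalization, \(\cZ(B\oplus B)=\cZ(B)^2\).
Put \(j_0:=\log m\), and let \(C_j\) be the full space for \(j\le j_0\).
Its minimum weight is \(1\ge\delta2^j\), and
\[
 \cZ(C_{j_0})=\Bigl(1+\frac{q-1}q\Bigr)^m\le2^m=q^{\delta k_{j_0}}.
\]
For \(j>j_0\), we will ensure that
\begin{equation}
 k_j\ge2(1-4\delta)k_{j-1},\qquad
 \cZ(C_j)\le q^{a_jk_j},\qquad
 a_j:=\delta+\sum_{i=j_0+1}^j\frac{2\delta}{k_i}.
 \label{eq:code-induction}
\end{equation}
The first inequality implies \(k_j\ge(3/2)^{j-j_0}m\), and hence \(a_j\le\delta+4\delta^2\le2\delta\).

Suppose that \(C_j\) has been constructed for some \(j\ge j_0\).
Set \(B:=C_j\oplus C_j\), \(r:=\lceil7\delta k_j\rceil\), and \(k':=2k_j-r\).
Since \(\delta k_j\ge1\), we have \(r\le8\delta k_j\) and \(k'\ge2(1-4\delta)k_j\).
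Let \(B'\) be a uniformly random subspace of \(B\) of codimension \(r\).

\step{Words of small weight.}
The number of \(\varphi\in B\) with \(\omega(\varphi)<\delta\) is at most \(q^{2\delta k_j}\cZ(B)\le q^{6\delta k_j}\).
The probability that \(B'\) contains a nonzero such word is therefore at most \(q^{6\delta k_j-r}\le1/q\).

\step{The weight enumerator.}
Let \(\EE_\varphi\) denote the uniform average over \(B\).
Jensen's inequality for the exponent \(k'/(2k_j)\le1\) gives
\[
 \EE_{B'}\sum_{0\ne\varphi\in B'}q^{-k'\omega(\varphi)}
 \le\EE_\varphi\,q^{k'(1-\omega(\varphi))}
 \le\Bigl(\EE_\varphi\,q^{2k_j(1-\omega(\varphi))}\Bigr)^{k'/(2k_j)}
 =\cZ(B)^{k'/(2k_j)}\le q^{a_jk'}.
\]
By Markov's inequality, with probability at least \(1/2\),
\[
 \cZ(B')\le1+2q^{a_jk'}\le4q^{a_jk'}=q^{a_jk'+2\delta}.
\]
As \(1/q<1/2\), some \(B'\) satisfies this bound and has minimum weight at least \(\delta2^{j+1}\).
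Taking it as \(C_{j+1}\) proves \eqref{eq:code-induction} at the next level, and thus \eqref{eq:enumerator}.
Finally, \(1-4\delta\ge2^{-8\delta}\) gives \(k_K\ge2^K(1-4\delta)^K\ge n^{1-8\delta}\).
\end{proof}

\subsection{A graph on which every codeword is connected}

We next place a code on the edges of a graph.
The vertex set consists of \(R\) consecutive copies of the index set of the code.

\begin{lemma}
\label{lem:graph}
Let \(n=2^K\) with \(K\ge1\), and let \(C\subseteq\F_q^n\) have cell distances \(d_j\ge\delta2^j\), where \(0<\delta\le1\).
Put
\[
 t:=\lceil2(K+1)/\delta^2\rceil,\qquad
 w_j:=\begin{cases}d_j,&j\le K,\\2^{j-K}d_K,&j>K,\end{cases}
\]
and let \(R\) be the least power of two with \(R\ge Kt\).
There are a loopless graph of degree at most five on \(\cV=\{0,\ldots,Rn-1\}\) and a linear bijection \(\varphi\mapsto\lambda^\varphi\) from \(C\) onto a code \(\cC\subseteq\F_q^\cE\) with the following properties.
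\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The code \(\cC\) is connected.
\item If \(U\subseteq\cV\) is a union of cells of level \(j\), then every \(\lambda\in\cC\) either vanishes on \(\partial U\) or has at least \(w_j\) nonzero entries there.
\item For \(U_0:=\{0,\ldots,n-1\}\), the restriction to \(\partial U_0\) is injective on \(\cC\).
\item At least \(R\wt(\varphi)\) vertices lie on an edge with \(\lambda^\varphi_e\ne0\).
\end{enumerate}
\end{lemma}

\begin{proof}
Identify \(\{0,\ldots,n-1\}\) with \(\F_2^K\) by binary expansion, and write \(\oplus\) for the addition in \(\F_2^K\).

\step{Choice of shifts.}
There are \(g_1,\ldots,g_t\in\F_2^K\) with
\begin{equation}
 \beta:=\max_{0\ne y\in\F_2^K}\Bigl|\frac1t\sum_{a=1}^t(-1)^{y\cdot g_a}\Bigr|<\delta.
 \label{eq:bias}
\end{equation}
Indeed, for independent uniform \(g_a\), Hoeffding's inequality bounds the probability of failure by \(2^K\cdot2e^{-t\delta^2/2}\le(2/e)^{K+1}<1\).
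Consider the \(Kt\) nonzero shifts
\[
 2^j+(g_a\bmod2^j),\qquad0\le j<K,\quad1\le a\le t.
\]
List them as \(h_0,\ldots,h_{R-1}\), repeating some of them if necessary.

\step{The graph.}
Write \((i,v)\) for the vertex \(in+v\), where \(0\le i<R\) and \(0\le v<n\).
The vertex \((i,v)\) emits a \emph{shift edge} to \((i,v\oplus h_i)\) and, if \(i\ge1\), a \emph{tree edge} to \((\lfloor i/2\rfloor,v)\).
We regard all emitted edges as distinct.
Each vertex lies on two shift edges and at most three tree edges.
Define \(\lambda^\varphi_e:=\varphi(v)\) for every edge \(e\) emitted by \((i,v)\).
Property~(iv) is immediate.
The set \(\partial U_0\) consists of the tree edges emitted by the vertices \((1,v)\), and these carry the word \(\varphi\).
This proves~(iii).

\step{Connectedness.}
Fix \(\varphi\ne0\), and keep only the edges with nonzero entry.
If \(\varphi(v)\ne0\), the tree edges connect the fiber \(\{(i,v)\,|\,0\le i<R\}\).
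Every remaining edge has an endpoint in such a fiber.
It therefore suffices to prove the following by induction on \(j\le K\): the fibers over the points of \(\operatorname{supp}\varphi\) in any one cell of level \(j\) lie in a single component.

For \(j=0\) there is at most one such fiber.
For the inductive step, we need only consider a cell of level \(j+1\) both of whose halves meet \(\operatorname{supp}\varphi\).
Let \(A_0,A_1\subseteq\F_2^j\) consist of the lowest \(j\) bits of the support points in the two halves.
Their densities satisfy \(p_0,p_1\ge\delta\).
Write \(\bar g_a:=g_a\bmod2^j\).
Fourier expansion on \(\F_2^j\), Parseval's identity, and \eqref{eq:bias} give
\[
 \frac1t\sum_{a=1}^t\EE_{v\in\F_2^j}\bigl[\1_{A_0}(v)\1_{A_1}(v\oplus\bar g_a)\bigr]
 =\sum_{y\in\F_2^j}\widehat{\1}_{A_0}(y)\widehat{\1}_{A_1}(y)\,
   \frac1t\sum_{a=1}^t(-1)^{y\cdot\bar g_a}
 \ge p_0p_1-\beta\sqrt{p_0p_1}>0.
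\]
Hence one of the shifts \(h_i=2^j+\bar g_a\) maps a support point \(v\) in the first half to a support point in the second half.
The shift edge emitted by \((i,v)\) joins their fibers, which completes the induction and proves~(i).

\step{Cuts along cells.}
Let \(j\le K\).
Then \(U\) is a union of sets \(\{i\}\times B\), with \(B\) a cell of level \(j\).
All tree edges emitted by \(\{i\}\times B\) end in the cell \(\{\lfloor i/2\rfloor\}\times B\), and all shift edges emitted by it end in the cell \(\{i\}\times(B\oplus h_i)\).
Each of these two bundles is therefore contained in \(\partial U\) or disjoint from it.
Each carries the word \(\varphi|_B\).
If one cut edge has a nonzero entry, at least \(d_j\) cut edges do.

Let \(j>K\), and assume \(U\ne\varnothing,\cV\).
The \(a\)-th cell consists of the copies \(i\) with \(\lfloor i/2^{j-K}\rfloor=a\), and the tree edges emitted by it end in the cell with index \(\lfloor a/2\rfloor\).
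Since repeated halving leads every index to zero, there is an \(a\ge1\) for which these two cells lie on different sides.
The tree edges emitted by cell \(a\) then contribute \(2^{j-K}\wt(\varphi)\ge w_j\) nonzero entries for every \(\varphi\ne0\).
This proves~(ii).
\end{proof}

\subsection{Proof of the power-law violation}
\label{subsec:violation-proof}

\begin{proof}[Proof of Theorem~\ref{thm:violation}]
\step{Choice of parameters.}
Let \(m\) be the power of two with \(64m\le\xi<128m\).
Then \(m\ge32\).
Put \(q:=2^m\), \(\delta:=1/m\), and \(b:=16m\), and note that
\begin{equation}
 8\delta<1024/\xi,\qquad4b\le\xi.
 \label{eq:parameters}
\end{equation}
Let \(n=2^K\) be the largest power of two with \(bn\le L\), so that \(K\ge2\) and \(mn>L/32\).
Take \(C\) from Lemma~\ref{lem:code} and \(\cC\) from Lemma~\ref{lem:graph}.
Then \(w_j=\delta2^j\) for every \(j\).
Choose \(\gamma\) as in Lemma~\ref{lem:entanglement} for \(U=U_0\).

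Each vertex carries at most \(15m\) qubits of \(\rho_\cC\).
Add independent maximally mixed qubits until it carries exactly \(b\).
Place the vertices along the chain in increasing order, preceded by \(L-bn\) further maximally mixed qubits.
This defines \(\rho\).
The added qubits change neither \(\Cor\) nor the mutual information.
The length of the chain satisfies
\[
 N\le RL\le4K(K+1)m^2L\le\xi^2L(\log L)^2.
\]

\step{Correlations.}
Let \(l:=\dist(X,Y)\ge\xi\), and choose \(j\ge0\) with \(b2^j\le l<b2^{j+1}\).
A cell of level \(j\) occupies at most \(l\) consecutive qubits, so it cannot meet both \(X\) and \(Y\).
Let \(U\) be the union of the cells of level \(j\) that meet \(X\).
Lemmas~\ref{lem:correlations} and~\ref{lem:graph} give
\[
 \Cor(X:Y)\le\Cor(U:U^c)\le q^{-\delta2^j/2}=2^{-2^j/2}\le2^{-l/(64m)}\le2^{-l/\xi}.
\]
Measuring single qubits cannot increase \(\Cor\), so this bound also holds for the classical distribution in~(iii).

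\step{Entanglement.}
Apart from added qubits, \(A\) consists of the vertices in \(U_0\).
The remaining assertions follow from Lemma~\ref{lem:graph}(iii) and Lemma~\ref{lem:entanglement}, with
\[
 \nu=m\dim C\ge(mn)^{1-8\delta}\ge(L/32)^{1-8\delta}\ge\tfrac1{32}\,L^{1-1024/\xi}.
 \qedhere
\]
\end{proof}

\section{The subvolume law}
\label{sec:subvolume}

We first convert decay of covariances into a bound on the mutual information of a short window.
This is the only place where the decay assumption is used.

\begin{lemma}
\label{lem:decoupling}
If \(X\) consists of \(x\ge1\) qubits and \(\Cor(X:Y)\le2^{-8x}\), then \(I(X:Y)\le1\).
\end{lemma}

\begin{proof}
Expand \(\rho_{XY}-\rho_X\otimes\rho_Y=2^{-x}\sum_PP\otimes D_P\) in the \(4^x\) Pauli operators on \(X\).
Definition \eqref{eq:cor} gives \(\|D_P\|_1\le\Cor(X:Y)\).
Hence \(\frac12\|\rho_{XY}-\rho_X\otimes\rho_Y\|_1\le\varepsilon:=2^{-6x-1}\).
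By Winter's continuity bound \cite[Lemma~2]{Winter16}, the conditional entropies \(S(XY)-S(Y)\) of two states at trace distance at most \(\varepsilon\) differ by at most
\[
 2\varepsilon x+(1+\varepsilon)\,h\Bigl(\frac\varepsilon{1+\varepsilon}\Bigr),
\]
where \(h\) is the binary entropy.
For our two states, the difference is \(I(X:Y)\), and the displayed expression is less than one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subvolume}]
Put \(J(B):=I(B:B^c)\), where the complement is taken in the whole chain.
For disjoint \(B',B''\) with union \(B\), the chain rule gives
\begin{equation}
 J(B')+J(B'')-J(B)=I(B':B'')+I(B':B''\,|\,B^c)\ge I(B':B''\,|\,B^c)\ge0.
 \label{eq:defect}
\end{equation}
In particular, \(J\) is subadditive.

\step{Averages over windows.}
For \(i\ge0\) and \(t\in\Z\), define
\[
 W_i(t):=[t,t+2^i)\cap A,\qquad
 F_i:=2^{-i}\sum_{t\in\Z}J(W_i(t)).
\]
The windows with \(t\) in one residue class modulo \(2^i\) partition \(A\).
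Hence \(J(A)\le F_i\) for every \(i\).
The numbers
\[
 \Delta_i(t):=J(W_i(t))+J(W_i(t+2^i))-J(W_{i+1}(t))
\]
are nonnegative and satisfy
\begin{equation}
 \sum_{t\in\Z}\Delta_i(t)=2^{i+1}(F_i-F_{i+1}).
 \label{eq:defect-sum}
\end{equation}
Thus \(F_i\) is nonincreasing, and \(F_i\le F_0\le2L\).

\step{Loss at intermediate scales.}
Let \(M=2^s\) be the power of two with \(32\xi\le M<64\xi\).
Fix \(i\) with \(x:=2^i\ge l_0\).
Starting from \(\widetilde B_0:=[t,t+x)\), double the interval \(s\) times, extending it alternately to the left and to the right.
This gives intervals \(\widetilde B_u=[t-c_u,t-c_u+2^ux)\), with offsets \(c_u\) independent of \(t\).
Put \(B_u:=\widetilde B_u\cap A\).
The chain rule, strong subadditivity, and \eqref{eq:defect} give
\begin{align}
 J(B_0)&=I(B_0:B_s^c)+\sum_{u=1}^sI(B_0:B_u\setminus B_{u-1}\,|\,B_u^c)\nonumber\\
 &\le I(B_0:B_s^c)+\sum_{u=1}^sI(B_{u-1}:B_u\setminus B_{u-1}\,|\,B_u^c)\nonumber\\
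 &\le I(B_0:B_s^c)+\sum_{u=1}^s\Delta_{i+u-1}(t-c_u).
 \label{eq:window}
\end{align}
The last two doublings add \(Mx/4\) and \(Mx/2\) sites on opposite sides.
If \(\widetilde B_s\subseteq A\), then \(\dist(B_0,B_s^c)\ge Mx/4\ge8\xi x\), and Lemma~\ref{lem:decoupling} gives \(I(B_0:B_s^c)\le1\).
There are at most \(L\) such values of \(t\).
For at most \(2Mx\) further values, \(\widetilde B_s\) meets \(A\) without being contained in it, and we use \(I(B_0:B_s^c)\le2x\).
For all other \(t\), the set \(B_0\) is empty.
Summing \eqref{eq:window} over \(t\), dividing by \(x\), and using \eqref{eq:defect-sum}, we obtain
\begin{equation}
 F_i\le\sum_{u=1}^s2^u(F_{i+u-1}-F_{i+u})+L2^{-i}+4M2^i.
 \label{eq:scale-inequality}
\end{equation}

\step{Iteration.}
Put \(T:=8M\), and let \(a\ge a_0:=\lceil\log l_0\rceil\) be an integer.
Sum \eqref{eq:scale-inequality} over \(a\le i<a+T\).
The left side is at least \(TF_{a+T}\).
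For each \(u\), the differences on the right telescope to at most \(F_a\), and \(\sum_u2^u\le2M\).
Therefore
\[
 F_{a+T}\le\tfrac14F_a+L2^{-a}+4M2^{a+T}.
\]
Write \(a_p:=a_0+pT\).
Since \(2^{-a_r}\le16^{-r}\), iteration yields
\[
 F_{a_p}\le4^{-p}\cdot2L+\sum_{r=0}^{p-1}4^{-(p-1-r)}\bigl(16^{-r}L+4M2^{a_p}\bigr)
 \le8L\,4^{-p}+6M2^{a_p}.
\]
Choose \(p:=\lfloor(\log L)/(2T)\rfloor\).
Then \(4^{-p}\le4L^{-1/T}\) and \(2^{a_p}\le2l_0\sqrt L\), so
\[
 I(A:A^c)\le F_{a_p}\le32L^{1-1/T}+12Ml_0\sqrt L.
\]
The theorem follows from \(T<512\xi\) and \(M<64\xi\).
\end{proof}

\section{Consequences and extensions of the construction}
\label{sec:extensions}

\subsection{Matrix product operators}
\label{subsec:mpo}

\begin{proof}[Proof of Corollary~\ref{cor:mpo}]
For each measurement outcome \(\kappa\), let \(\Lambda_\kappa\) be the corresponding unnormalized branch of the protocol in Definition~\ref{def:bell}.
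It is a tensor product of maps on \(A\) and \(A^c\), so it does not increase the operator Schmidt rank.
We have \(\Lambda_\kappa(\rho)=p_\kappa\Phi\), where \(\Phi\) is the state of \(\nu\) Bell pairs and \(\sum_\kappa p_\kappa=1\).
Together the branches form a channel, which gives
\[
 \sum_\kappa\|\Lambda_\kappa(\rho-\sigma)\|_1\le\|\rho-\sigma\|_1\le\tfrac12.
\]
Hence there is a \(\kappa\) with \(p_\kappa>0\) for which \(\sigma':=\Lambda_\kappa(\sigma)/p_\kappa\) satisfies \(\|\Phi-\sigma'\|_2\le\|\Phi-\sigma'\|_1\le\frac12\).
The operator \(\Phi\) has \(4^\nu\) operator Schmidt coefficients, all equal to \(2^{-\nu}\).
If \(\sigma\) has operator Schmidt rank \(r\), the Eckart--Young theorem gives \(1-r4^{-\nu}\le\|\Phi-\sigma'\|_2^2\le\frac14\).
The last assertion follows by taking \(\xi>1024/\varepsilon\) and using \(L\le N\le\xi^2L(\log L)^2\).
\end{proof}

\subsection{Translation invariance}
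\label{subsec:ring}

Averaging over translations can create long-range correlations, because two distant regions may both detect the translation.
We prevent this by making every stabilizer so large that one of any two distant regions is maximally mixed.

\begin{proof}[Proof of Proposition~\ref{prop:ring}]
Take \(m,q,\delta,b\) as in Subsection~\ref{subsec:violation-proof}, and take \(C\) from Lemma~\ref{lem:code} with \(n=2^K\) large.
By \eqref{eq:enumerator} and \(\delta\le1/32\), at most \(q^{3k/4+2\delta k}\le q^{13k/16}\) words of \(C\) have weight less than \(3n/4\).
Some subspace \(C_*\subseteq C\) of codimension \(\lfloor13k/16\rfloor+1\) contains no nonzero word of this kind.
It has the same cell distances, and \(\dim C_*\ge k/8\) once \(k\ge16\).

Apply Lemma~\ref{lem:graph} to \(C_*\), and place the resulting state on a ring of \(N=bRn\) qubits, with \(b\) qubits per vertex as before.
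Let \(\rho^{(1)},\ldots,\rho^{(N)}\) be its translates, and let \(\bar\rho\) be their average.
Each translate has \((\xi,\xi)\)-exponential decay of correlations by the argument of Subsection~\ref{subsec:violation-proof}.
By Lemma~\ref{lem:graph}(iv), every \(T(s)\) with \(s\ne0\) has a traceless factor on a data register of at least three quarters of the vertices.
Consequently, any set of qubits that meets fewer than three quarters of the vertices is maximally mixed.

Let \(\dist(X,Y)\ge\xi\).
By \eqref{eq:parameters}, the \(b\)-neighborhoods of \(X\) and \(Y\) are disjoint.
One of them, say that of \(X\), has at most \(N/2\) sites.
In every translate, \(X\) then meets at most half of the vertices, so \(\rho^{(a)}_X\) is maximally mixed for all \(a\).
It follows that
\[
 \bar\rho_{XY}-\bar\rho_X\otimes\bar\rho_Y
 =\frac1N\sum_{a=1}^N\bigl(\rho^{(a)}_{XY}-\rho^{(a)}_X\otimes\rho^{(a)}_Y\bigr),
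\]
and \(\bar\rho\) has \((\xi,\xi)\)-exponential decay of correlations.

An arc \(A\) of length \(N/2\) meets at most \(Rn/2+1<3Rn/4\) vertices in every translate.
Thus \(\bar\rho_A\) and \(\bar\rho_{A^c}\) are maximally mixed.
By \eqref{eq:entropy}, \(S(\bar\rho)\le N-2m\dim C_*+\log N\), and therefore
\[
 I(A:A^c)\ge\tfrac14m\,n^{1-8\delta}-\log N.
\]
For fixed \(\xi\), we have \(N=O(n(\log n)^2)\).
Since \(8\delta<1024/\xi\), the right side exceeds \(N^{1-1024/\xi}\) for all large \(K\).
\end{proof}

\subsection{Higher dimensions}
\label{subsec:volume}

In dimension \(D\ge2\), a cube of side \(l\) contains at least \(l^2\) sites.
The cell distances therefore need only grow like the square root of the cell size, and the losses of rate become summable.

\begin{proof}[Proof of Proposition~\ref{prop:volume}]
Put \(q:=4\), \(K:=Dh_0\), and \(d_j:=2^{(j-10)/2}\).

\step{The code.}
Let \(C_j\) be the full space \(\F_4^{2^j}\) for \(j\le10\).
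For \(j>10\), the space \(\F_4^{2^j}\) contains at most \((4\cdot2^j)^{d_j}\) words of weight less than \(d_j\).
Put
\[
 r_j:=\lfloor d_j(1+j/2)\rfloor+1\le jd_j,
 \qquad\text{so that}\qquad
 \sum_{j>10}r_j2^{-j}\le\frac1{32}\sum_{j\ge1}j2^{-j/2}<\frac12.
\]
We can then choose successively subspaces \(C_j\subseteq C_{j-1}\oplus C_{j-1}\) of codimension \(r_j\) with minimum weight at least \(d_j\).
The last inequality guarantees \(\dim C_j\ge2^{j-1}\) at every step.
The code \(C:=C_K\) has cell distances \(d_j\).
Apply Lemma~\ref{lem:graph} with \(\delta:=d_K2^{-K}\).
It gives \(w_j\ge2^{(j-10)/2}\) for all \(j\).
Choose \(\gamma\) as in Lemma~\ref{lem:entanglement} for \(U=U_0\).

\step{The embedding.}
Map the vertices injectively to \(\Z^D\) by distributing their binary digits cyclically among the \(D\) coordinates, starting with the lowest digit.
Each cell of level \(Dh\) then lies in a cube of side \(2^h\), and \(U_0\) fills a cube of side \(2^{h_0}\), which we translate to \(A\).
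A vertex carries at most \(30\) qubits.
Add maximally mixed qubits to obtain a box with \(30\) qubits per site.
By Lemma~\ref{lem:entanglement}, the state contains \(2\dim C\ge2^K=|A|\) Bell pairs across \(A\).

If \(l:=\dist(X,Y)\ge1\), choose \(h\) with \(2^h\le l<2^{h+1}\).
No cell of level \(Dh\) meets both \(X\) and \(Y\), and \(w_{Dh}\ge2^{h-5}\ge l/64\).
Lemma~\ref{lem:correlations} gives \(\Cor(X:Y)\le4^{-w_{Dh}/2}\le2^{-l/64}\).
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AR94}
N.~Alon and Y.~Roichman, \emph{Random Cayley graphs and expanders}, Random Structures Algorithms \textbf{5}, 271--284 (1994).

\bibitem{AP05}
K.~M.~R.~Audenaert and M.~B.~Plenio, \emph{Entanglement on mixed stabilizer states: normal forms and reduction procedures}, New J. Phys. \textbf{7}, 170 (2005).

\bibitem{BCP22}
A.~Bluhm, \'A.~Capel, and A.~P\'erez-Hern\'andez, \emph{Exponential decay of mutual information for Gibbs states of local Hamiltonians}, Quantum \textbf{6}, 650 (2022), arXiv:2104.04419.

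\bibitem{BCLMP15}
F.~G.~S.~L.~Brand\~ao, T.~S.~Cubitt, A.~Lucia, S.~Michalakis, and D.~P\'erez-Garc\'ia, \emph{Area law for fixed points of rapidly mixing dissipative quantum systems}, J. Math. Phys. \textbf{56}, 102202 (2015), arXiv:1505.02776.

\bibitem{BH13}
F.~G.~S.~L.~Brand\~ao and M.~Horodecki, \emph{An area law for entanglement from exponential decay of correlations}, Nature Phys. \textbf{9}, 721--726 (2013), arXiv:1309.3789.

\bibitem{BH15}
F.~G.~S.~L.~Brand\~ao and M.~Horodecki, \emph{Exponential decay of correlations implies area law}, Commun. Math. Phys. \textbf{333}, 761--798 (2015), arXiv:1206.2947.

\bibitem{Cho18}
J.~Cho, \emph{Realistic area-law bound on entanglement from exponentially decaying correlations}, Phys. Rev. X \textbf{8}, 031009 (2018), arXiv:1706.09379.

\bibitem{CG88}
B.~Chor and O.~Goldreich, \emph{Unbiased bits from sources of weak randomness and probabilistic communication complexity}, SIAM J. Comput. \textbf{17}, 230--261 (1988).

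\bibitem{DLT02}
D.~P.~DiVincenzo, D.~W.~Leung, and B.~M.~Terhal, \emph{Quantum data hiding}, IEEE Trans. Inf. Theory \textbf{48}, 580--598 (2002).

\bibitem{Hastings07}
M.~B.~Hastings, \emph{An area law for one-dimensional quantum systems}, J. Stat. Mech. P08024 (2007).

\bibitem{Hastings07b}
M.~B.~Hastings, \emph{Entropy and entanglement in quantum ground states}, Phys. Rev. B \textbf{76}, 035114 (2007).

\bibitem{HK06}
M.~B.~Hastings and T.~Koma, \emph{Spectral gap and exponential decay of correlations}, Commun. Math. Phys. \textbf{265}, 781--804 (2006).

\bibitem{HLW06}
P.~Hayden, D.~W.~Leung, and A.~Winter, \emph{Aspects of generic entanglement}, Commun. Math. Phys. \textbf{265}, 95--117 (2006).

\bibitem{KE13}
M.~J.~Kastoryano and J.~Eisert, \emph{Rapid mixing implies exponential decay of correlations}, J. Math. Phys. \textbf{54}, 102201 (2013), arXiv:1303.6304.

\bibitem{LR73}
E.~H.~Lieb and M.~B.~Ruskai, \emph{Proof of the strong subadditivity of quantum-mechanical entropy}, J. Math. Phys. \textbf{14}, 1938--1941 (1973).

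\bibitem{NS06}
B.~Nachtergaele and R.~Sims, \emph{Lieb--Robinson bounds and the exponential clustering theorem}, Commun. Math. Phys. \textbf{265}, 119--130 (2006).

\bibitem{NN93}
J.~Naor and M.~Naor, \emph{Small-bias probability spaces: efficient constructions and applications}, SIAM J. Comput. \textbf{22}, 838--856 (1993).

\bibitem{Varshamov57}
R.~R.~Varshamov, \emph{Estimate of the number of signals in error correcting codes}, Dokl. Akad. Nauk SSSR \textbf{117}, 739--741 (1957).

\bibitem{Winter16}
A.~Winter, \emph{Tight uniform continuity bounds for quantum entropies: conditional entropy, relative entropy distance and energy constraints}, Commun. Math. Phys. \textbf{347}, 291--313 (2016).

\bibitem{WVHC08}
M.~M.~Wolf, F.~Verstraete, M.~B.~Hastings, and J.~I.~Cirac, \emph{Area laws in quantum systems: mutual information and correlations}, Phys. Rev. Lett. \textbf{100}, 070502 (2008), arXiv:0704.3906.

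\end{thebibliography}
\end{document}
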